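\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\p}{\partial}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\cl}{\mathcal}
\newcommand{\ti}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Instability and continuation of bubbling wave maps]{Rotational instability and continuation past blow-up for wave maps of degree one}
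\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider degree one wave maps from $\R^{1+2}$ to the two-sphere that commute with rotations but need not be co-rotational. We prove that the blow-up of Rapha\"el and Rodnianski, which is stable among co-rotational maps, has codimension exactly one in this class. Nearby data blow up if they lie on a Lipschitz hypersurface. All other nearby solutions stay regular for a fixed time beyond the original singularity: the bubble stops at a positive scale, turns quickly by the angle $\pi$, and expands to a fixed size along the mirror image of its collapse. Limits of these regular solutions continue the singular one with the same energy and degree. This proves a conjecture of Merle, Rapha\"el and Rodnianski in degree one, and answers for this blow-up regime a question of Jendrej, Lawrie and Rodriguez.
\end{abstract}

\maketitle

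\section{Introduction}

A map $U:\R^{1+2}\to\Sp^2\subset\C\times\R$ is a wave map if
\begin{equation}\label{eq:wm}
\p_t^2U-\Delta U=(|\nabla U|^2-|\p_tU|^2)U .
\end{equation}
We call $U$ \emph{equivariant} if, in polar coordinates $(r,\vartheta)$,
\[
U(t,r,\vartheta)=\big(e^{i\vartheta}\psi(t,r),\,u_3(t,r)\big),
\]
and we identify it with $u=(\psi,u_3)$. We call it \emph{co-rotational} if in addition $\psi$ is real. Then $u=(\sin\Phi,\cos\Phi)$ and \eqref{eq:wm} becomes the scalar equation
\[
\p_t^2\Phi-\p_r^2\Phi-\frac1r\p_r\Phi+\frac{\sin2\Phi}{2r^2}=0
\]
studied in \cite{KST,RR,JLR}. Much of the literature, including \cite{JLR}, uses the word ``equivariant'' for this smaller class.

The conserved energy is
\[
\cl E=\pi\int_0^\infty\Big(|\p_tu|^2+|\p_ru|^2+\frac{|\psi|^2}{r^2}\Big)r\ud r .
\]
We consider maps of degree one, with $u_3=1$ at $r=0$ and $u_3=-1$ at $r=\infty$. Their energy is at least $4\pi$, with equality for the harmonic maps
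\[
Q_\zeta(r)=\Big(\frac{2\zeta r}{|\zeta|^2+r^2},\ \frac{|\zeta|^2-r^2}{|\zeta|^2+r^2}\Big),\qquad\zeta\in\C\setminus\{0\}.
\]
The modulus of $\zeta$ is the scale of the bubble and its argument is the angle of rotation. Throughout the paper we assume
\begin{equation}\label{eq:small}
\cl E<4\pi+\pi\eps_0^2,
\end{equation}
where $\eps_0$ is a small absolute constant. Fix $0\le\eta\in C_c^\infty((-\frac12,\frac12))$ and put
\begin{equation}\label{eq:zeta}
\zeta(t):=\int_0^\infty\psi(t,r)\,\eta(u_3(t,r))\ud r,
\end{equation}
with $\eta$ normalized so that the integral equals $\zeta$ for $u=Q_\zeta$. Then $u(t)$ is uniformly within $O(\eps_0)$ of $Q_{\zeta(t)}$; see Lemma~\ref{l:close}.

The phase space $\cl X$ is the Banach manifold of degree one equivariant data $(U_0,U_1)$ with $\nabla U_0,U_1\in H^1(\R^2)$, in the topology of $(L^\infty\cap\dot H^1\cap\dot H^2)\times H^1$. A solution is \emph{regular} as long as it is continuous with values in $\cl X$. A regular solution with smooth data is smooth.

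\subsection{Main results}
Rapha\"el and Rodnianski \cite[Theorem 1.1]{RR} constructed a set of data in $\cl X$, open among co-rotational data, whose solutions blow up at a finite time $T$. It contains smooth data, and it can be chosen with energy as close to $4\pi$ as one likes. We call these the \emph{Rapha\"el--Rodnianski solutions}. Their rate, with the constant found by Kim \cite{Kim}, is
\begin{equation}\label{eq:RRrate}
\zeta(T-s)=\big(2e^{-1}+o(1)\big)\,s\,e^{-\sqrt{|\log s|}}\quad\text{as }s\to0^+ .
\end{equation}
Two questions about these solutions have remained open.
\begin{itemize}
\item \emph{Is the singularity stable outside the co-rotational class?} The problem is posed in \cite[Comment 5]{RR}. Merle, Rapha\"el and Rodnianski \cite[Comment 2]{MRR} conjectured that generic equivariant perturbations destroy it. Kim \cite[Remark 1.6]{Kim} states the expected picture as an open problem: blow-up should have codimension one, and the other solutions should stop concentrating, turn by $\pi$, and spread out.
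\item \emph{How should a solution be continued past its singularity?} Jendrej, Lawrie and Rodriguez \cite[Section 1.2.2]{JLR} proposed to reattach the bubble, in some cases after a half turn, so that energy and degree are conserved. They asked whether such continuations describe nearby regular solutions outside the co-rotational class.
\end{itemize}

We call a subset of $\cl X$ a \emph{Lipschitz hypersurface} if it is locally, in a $C^1$ chart, the graph of a Lipschitz function over a closed hyperplane.

\begin{theorem}[Main Theorem]\label{t:main}
Let $u$ be a Rapha\"el--Rodnianski solution satisfying \eqref{eq:small}, with blow-up time $T$. There exist $s_0\in(0,\frac12)$, a neighborhood $\cl N\subset\cl X$ of its initial data, and a Lipschitz hypersurface $\cl M\subset\cl N$ containing all co-rotational data in $\cl N$, with the following properties.
\begin{itemize}
\item[\textbf{(a)}] \textbf{Dichotomy:} A solution with data in $\cl M$ blows up at a time $T'<T+s_0/2$, at the scale $(T'-t)^{1+o(1)}$. A solution with data in $\cl N\setminus\cl M$ is regular on $[0,T+s_0]$.
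\item[\textbf{(b)}] \textbf{Rotation:} Let $u_n$ be solutions with data in $\cl N\setminus\cl M$ converging to those of $u$, and let $\zeta_n$ be their parameters \eqref{eq:zeta}. There are $T_n\to T$, $\tau_n\to0^+$ and signs $\iota_n$ such that
\[
\frac{\zeta_n(T_n+\tau_ny)}{\zeta_n(T_n)}-(1+i\iota_ny)\to0\quad\text{locally uniformly in }y\in\R .
\]
\item[\textbf{(c)}] \textbf{Continuation:} A subsequence of $u_n$ converges to a weak solution $\ti u$ of \eqref{eq:wm} on $[0,T+s_0]$, with $\nabla_{t,x}U_n\to\nabla_{t,x}\ti U$ strongly in $L^2([0,T+s_0]\times\R^2)$. Every such limit equals $u$ for $t<T$, has degree one for all $t\ne T$, and has energy $\cl E(u)$ for almost every $t$. Its parameter satisfies
\begin{equation}\label{eq:reflect}
\ti\zeta(T+s)=-\big(1+O(|\log s|^{-1/6})\big)\,\zeta(T-s),\qquad0<s\le s_0 .
\end{equation}
\end{itemize}
\end{theorem}

Thus the bubble comes out of the singularity rotated by $\pi$, at the rate \eqref{eq:RRrate} and with the same constant.

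\begin{remark}[Smooth perturbations]
The time $s_0$ does not depend on the distance to $\cl M$, so the lifespan is discontinuous at the data of $u$. The proof gives an open set of directions that cross $\cl M$. If $u$ is smooth, the singularity is therefore removed by compactly supported perturbations that are arbitrarily small in $C^\infty$. In particular it is unstable for \eqref{eq:wm} without symmetry.
\end{remark}

\begin{remark}[Dependence on earlier work]
The dichotomy and the reflection law are proved on an open set $\cl U\subset\cl X$ given by explicit inequalities; see \eqref{eq:U} and Propositions~\ref{p:dich}, \ref{p:graph} and \ref{p:exp}. The analysis of \cite{RR} is needed only to check that its solutions enter $\cl U$, and for their rate.
\end{remark}

\begin{remark}[What is not proved]
We do not show that the limit $\ti u$ is unique, or that it is co-rotational inside the forward light cone of the singularity. We make no claim about times after $T+s_0$, or about generic perturbations without symmetry.
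\end{remark}

\subsection{Discussion of Theorem~\ref{t:main}}

\subsubsection{Why the bubble comes back}
Over a bounded range of scales, $\zeta$ moves in $\C$ almost along a straight line, with a small speed $b$. Blow-up means hitting the origin. This is an open condition on the real axis and a condition of codimension one in the plane. A line that narrowly misses the origin changes its argument by almost $\pi$.

This picture says nothing about the expansion, which passes through an unbounded number of scales as the data approach $\cl M$. At the turning point the speed tends to zero, and almost all of the kinetic energy has left the neighborhood of the bubble. That energy is stored in the tail of the velocity field, which decays only like $1/r$. We show that the bubble recovers it as its light cone grows. The tool is the momentum carried by the resonance of the linearized operator, which is specific to degree one.

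\subsubsection{Relationship with previous work}
Co-rotational blow-up was constructed in \cite{KST,RS,RR}. Its dependence on the radiation was studied in \cite{JLR}, and further smooth regimes were found in \cite{Jeong}. Soliton resolution in this class is proved in \cite{DKMM,JL}. For recent co-rotational results in higher degree, see \cite{JK,KP,JYZ}.

Outside this class, Krieger, Miao and Schlag \cite{KMS} proved stability of solutions of the type constructed in \cite{KST}, with nearly self-similar rate, under smooth perturbations supported inside the light cone. Those solutions are singular along the cone and do not belong to $\cl X$.

The fast half turn was predicted by van den Berg and Williams \cite{vdBW} for the Landau--Lifshitz--Gilbert equation. For Schr\"odinger maps, \cite{MRR} constructs blow-up by selecting one parameter. Kim and Kwon \cite{KK} constructed families exhibiting rotational instability for the self-dual Chern--Simons--Schr\"odinger equation; see also \cite{MRS} for the instability of Bourgain--Wang solutions. Theorem~\ref{t:main} treats every datum in a neighborhood. Reattachment of a bubble for the harmonic map heat flow is due to Topping \cite{Top}.

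\subsection{Outline of the proof}
In Section~\ref{s:prelim} we write \eqref{eq:wm} as a first order system in a parallel frame, following \cite{CSU,BKT}. The use of the Bogomol'nyi factorization to control second derivatives goes back to \cite{RS,RR}.

Section~\ref{s:decay} proves local energy decay modulo the resonance. It combines a localized virial identity, related to those in \cite{RS,JLR}, with Widman's hole-filling argument \cite{Wid}.

In Section~\ref{s:lin} we apply this estimate to the linearization of \eqref{eq:wm} around the solution itself. Taking $\p_tu$ as the linearized solution gives the straight line motion, a form of the geodesic approximation \cite{MS}. Taking a general linearized solution gives an invariant cone, from which we obtain $\cl M$ in Section~\ref{s:manifold}.

In the expanding phase the $H^2$ norm is too large to be useful. In Section~\ref{s:exp} we use only the local energy, and compare the momentum at two times placed symmetrically about the turning point. Their difference obeys a damped recursion, which gives the reflection law. Section~\ref{s:proof} completes the proof.

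\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
We write $\la f,g\ra=\int_0^\infty fg\,r\ud r$. The norms of $L^2(r\ud r)$ and $L^p(r\ud r)$ are $\|\cdot\|$ and $\|\cdot\|_p$, and $\|\cdot\|_{(R)}$ is the $L^2$ norm on $\{r\le R\}$. We set $\|f\|_H^2=\|\p_rf\|^2+\|f/r\|^2$, so that $\|f\|_\infty\lesssim\|f\|_H$. We fix a smooth nonincreasing cutoff $\chi_R=\chi_1(\cdot/R)$, equal to $1$ for $r\le R$ and to $0$ for $r\ge2R$.

Given a scale $\lam>0$, let $\|f\|_\loc=\|f/(1+r/\lam)\|$ and
\[
\ph=\frac{2r}{\lam^2+r^2},\qquad\mu=\frac{\lam^2-r^2}{\lam^2+r^2},\qquad A_\lam=\p_r-\frac\mu r,\qquad A_\lam^*=-\p_r-\frac{1+\mu}r .
\]
Thus $Q_z=(z\ph,\mu)$ when $|z|=\lam$. Direct computation gives
\begin{equation}\label{eq:ids}
\begin{gathered}
A_\lam\ph=0,\qquad A_\lam\frac{\ph^2}r=-\frac{\ph^3}r,\qquad\p_\lam\ph=-\frac{\lam\ph^2}r,\qquad\p_r\mu=-\frac{\lam^2\ph^2}r,\\
\p_r\frac\ph r=-\frac{\ph^2}r,\qquad\int_0^\infty\ph^3\ud r=\frac2{\lam^2},\qquad\|\ph\|_{(R)}^2=4\log\frac R\lam+O(1)\quad(R\ge\lam).
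\end{gathered}
\end{equation}
Define $c[\xi]=\int_0^\infty\xi\,\eta(\mu)\ud r$. Then $c[\ph]=1$, $|c[\xi]|\lesssim\|\xi\|_\loc$, and
\begin{equation}\label{eq:coer}
\|\xi-c[\xi]\ph\|_H\lesssim\|A_\lam\xi\| .
\end{equation}
Indeed, $\xi$ differs by a multiple of $\ph$ from $\ph\int_\lam^r\ph^{-1}A_\lam\xi\ud r'$. In the variable $x=\log r$, the latter is bounded by a constant times the convolution of $r|A_\lam\xi|$ with $e^{-|x|}$.

\subsection{The Cauchy problem}
Equation \eqref{eq:wm} is locally well-posed in $\cl X$, by a contraction argument with $\nabla_{t,x}U\in C_tH^1\cap L^4_tL^\infty_x$. The flow over a fixed time is a smooth local diffeomorphism.

By Tao's theorem \cite{Tao}, $H^2\times H^1$ data with small energy give global $H^2$ solutions. With finite speed of propagation, this shows that a regular solution extends past a given time if, up to that time, the energy on all discs of some fixed radius is below an absolute constant. By \eqref{eq:small}, equivariance and Lemma~\ref{l:close} below, \emph{a solution remains regular as long as $|\zeta|$ stays bounded away from zero}.

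\subsection{The parallel frame}
Let $\mathbf n(u)=(u_3\psi,u_3^2-1)$ be the tangent projection of the vector $(0,-1)$. Its length is $|\psi|$ and its covariant differential is $u_3\,\mathrm du$. At each time, choose the orthonormal frame of $T_u\Sp^2$ which is parallel in $r$ and tends to $((-1,0),(-i,0))$ as $r\to\infty$. It identifies tangent vectors with complex numbers. Let $v,q,\nu$ be the coordinates of $\p_tu,\p_ru,\mathbf n(u)$, and put
\[
w=q-\frac\nu r,\qquad A=\p_r-\frac{u_3}r,\qquad A^*=-\p_r-\frac{1+u_3}r .
\]
The Bogomol'nyi identity reads $\cl E=4\pi+\pi\|(v,w)\|^2$. Hence $\|(v,w)\|<\eps_0$.

To see that the frame exists, compare it with the frame on $\Sp^2\setminus\{(0,1)\}$ which is parallel along meridians and has the same value at the south pole. In that frame $\mathbf n$ has coordinate $\psi$. Its connection form is, up to sign, $\Im(\bar\psi\,\mathrm d\psi)/(1-u_3)$, which vanishes on $\mathbf n$. So on any half-line $r\ge r_1$ where $u_3\le\frac34$,
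\begin{equation}\label{eq:alpha}
\psi=e^{i\alpha}\nu,\qquad\alpha(\infty)=0,\qquad|\p_r\alpha|\lesssim|\psi||w|,\qquad|\p_t\alpha|\lesssim|a|+|\psi||v| .
\end{equation}
Here $|\psi||w|\in L^1(\mathrm dr)$, and $a$ is the connection coefficient defined next.

Let the data depend in a $C^1$ way on a real parameter $\sigma$, and let $\delta$ be a constant real linear combination of $\p_t$ and $\p_\sigma$. We call the coordinate $\xi$ of $\delta u$ a \emph{Jacobi field}. In particular $v$ is a Jacobi field. The covariant derivative in the direction $\delta$ is $D_\delta=\delta+ia_\xi$, and we write $D_t=\p_t+ia$. The pair $(\xi,D_t\xi)$ is continuous in time with values in $H\times L^2$.

Since the sphere has curvature one, $[D_\delta,\p_r]=-i\Im(\bar\xi q)$ and $[D_t,D_\delta]=-i\Im(\bar v\xi)$. We obtain
\begin{equation}\label{eq:var}
\begin{gathered}
a_\xi=-\int_r^\infty\Im(\bar\xi q)\ud r',\qquad D_\delta\nu=u_3\xi,\qquad\delta u_3=-\Re(\bar\nu\xi),\\
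D_\delta v=D_t\xi,\qquad D_\delta w=A\xi .
\end{gathered}
\end{equation}
Equation \eqref{eq:wm} says $D_tv=\p_rq+q/r-u_3\nu/r^2$. As $\p_r\nu=u_3q$, we arrive at
\begin{equation}\label{eq:dirac}
D_tv=-A^*w,\qquad D_tw=Av .
\end{equation}
This implies $\p_t(|v|^2+|w|^2)=\frac2r\p_r(r\Re\bar vw)$, and therefore
\begin{equation}\label{eq:fsp}
\|(v,w)(t)\|_{(R)}\le\|(v,w)(t')\|_{(R+|t-t'|)} .
\end{equation}
Commuting derivatives in \eqref{eq:var} and \eqref{eq:dirac} gives the linearized equations
\begin{equation}\label{eq:jacobi}
\begin{aligned}
D_t(D_t\xi)&=-A^*(A\xi)-\frac{\nu\bar\xi w}r-i\Im(\bar\xi w)w-i\Im(\bar v\xi)v,\\
D_t(A\xi)&=A(D_t\xi)+\frac{\bar\nu v\xi}r-i\Im(\bar vw)\xi .
\end{aligned}
\end{equation}

We will use quadratic identities for $L^2$ solutions of such systems. They hold in $r>0$ by mollification, since the principal part has constant coefficients. Logarithmic cutoffs show that there is no energy flux at $r=0$ or $r=\infty$.

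\subsection{The modulation parameter}
It is convenient to use the analogue of \eqref{eq:zeta} in the frame:
\[
z=\int_0^\infty\nu\,\eta(u_3)\ud r,\qquad\lam=|z|,\qquad\beta=-c[v],\qquad g=|(\nu,u_3)-Q_z| .
\]
From now on $\ph,\mu,c[\cdot]$ refer to this $\lam$, except in Section~\ref{s:decay} and Appendix~\ref{a:RR}. Note that $|\beta|\lesssim\eps_0$.

\begin{lemma}\label{l:close}
We have $z\ne0$, and $\eta(u_3)$ is supported in $[\lam/2,2\lam]$. If $J(r)$ is the smallest interval containing $r$ and $[\lam/2,2\lam]$, then
\begin{equation}\label{eq:gpt}
g(r)\lesssim\int_{J(r)}\min\Big(\frac r{r'},\frac{r'}r\Big)|w(r')|\ud r' .
\end{equation}
Consequently
\begin{equation}\label{eq:gen}
\sup_{r\le R}g+\|g/r\|_{(R)}\lesssim\|w\|_{(R)}\qquad(2\lam\le R\le\infty).
\end{equation}
The same statements hold for $|u-Q_\zeta|$, and $|\zeta|=(1+O(\eps_0))\lam$.
\end{lemma}

\begin{proof}
In the variable $x=\log r$, both sphere-valued functions $u$ and $(\nu,u_3)$ solve $\p_xy=\mathbf n(y)+O(r|w|)$. We treat the second. Choose $r_0$ with $u_3(r_0)=0$, and let $z_0=r_0\nu(r_0)$. The stereographic coordinates $y_\pm=\nu/(1\pm u_3)$ have modulus one at $r_0$, and
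\[
\p_xy_\pm=\pm y_\pm+O(r|w|)\qquad\text{as long as }|y_\pm|\le2 .
\]
Use $y_-$ for $r\ge r_0$ and $y_+$ for $r\le r_0$. Since $\|rw\|_{L^2(\mathrm dx)}<\eps_0$, Duhamel's formula keeps $|y_\pm|\le2$ there. It also bounds $|(\nu,u_3)-Q_{z_0}|$ by the integral in \eqref{eq:gpt}, taken between $r_0$ and $r$.

Thus $\eta(u_3)$ is supported in $[0.55r_0,1.8r_0]$, and $|z-z_0|/r_0$ is bounded by a constant times the integral of $|w|$ over that interval. This gives \eqref{eq:gpt}. Young's inequality in $x$ gives \eqref{eq:gen}.
\end{proof}

\begin{lemma}\label{l:mod}
Let $\xi$ be a Jacobi field, let $c\in\C$, and set
\[
\cl R(r)=\int_r^\infty\Big(|\xi-c\ph|\frac{\lam\ph}{r'}+|\xi|\Big(|w|+\frac g{r'}\Big)\Big)\ud r' .
\]
Then
\[
\Big|a_\xi-\Im(\bar zc)\frac\ph r\Big|\le\cl R(r),\qquad|\delta z+c|\lesssim\lam\cl R(\lam/2)+|c|\,\|w\|_{(2\lam)} .
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:var}, \eqref{eq:ids} and $|q-z\ph/r|\le|w|+g/r$. Next,
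\[
\delta z=\int_0^\infty\big(\delta\nu\,\eta(u_3)+\nu\eta'(u_3)\delta u_3\big)\ud r,\qquad\delta\nu=u_3\xi-ia_\xi\nu .
\]
Replace $(\nu,u_3,\xi,a_\xi)$ by $(z\ph,\mu,c\ph,\Im(\bar zc)\ph/r)$. The resulting error is supported in $[\lam/2,2\lam]$, and its integral has the stated size. After the replacement, $(\delta\nu,\delta u_3)$ becomes
\[
\big({-c\ph}+z\Re(\bar zc)\ph^2/r,\ -\Re(\bar zc)\ph^2\big).
\]
This is the derivative of $Q_z$ in the direction $-c$. By the normalization of $\eta$, the integral becomes $-c$.
\end{proof}

\section{Local energy decay modulo the resonance}\label{s:decay}

In this section $\lam(t)$ is a given function.

\begin{lemma}\label{l:decay}
There is an absolute constant $\gamma\in(0,1)$ with the following property. Let $K\ge1$, let $I$ be an interval of length $R\ge2K$, and let $\lam\in C^1(I)$ satisfy $K^{-1}\le\lam\le K$ and $|\lam'|\le\kappa$. Suppose that $f,h\in C(I;L^2)$ solve
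\[
\p_tf+A_\lam^*h=F,\qquad\p_th-A_\lam f=G,
\]
with $\|(f,h)\|_{(R)}\le1$ and $\|\min(r,1)(F,G)\|_{(R)}\le\kappa$ on $I$. Then, for $K\le\rho\le R$,
\[
\cl D(\rho):=\frac1R\int_I\min_{c\in\C}\|(f-c\ph,h)\|_{(\rho)}^2\ud t\lesssim_K(\log R)^{1/2}(1+\kappa R)\Big(\frac\rho R\Big)^\gamma .
\]
\end{lemma}

\begin{proof}
We may assume that all functions are real. Let $K\le\rho\le R/2$ and $\chi=\chi_\rho$, and let $\|\cdot\|_{\rm an}$ be the $L^2$ norm on the annulus $\rho\le r\le2\rho$. Put
\[
Z=\la\chi\ph,\ph\ra,\qquad c=\la f,\chi\ph\ra/Z,\qquad\ti f=f-c\ph .
\]
Then $1\lesssim Z\lesssim_K\log R$, $|c|\lesssim Z^{-1/2}$ and $\|\ti f\|_{(2\rho)}\lesssim1$. The pair $(\ti f,h)$ solves the same system with $F$ replaced by $\ti F-c'\ph$, where $\ti F=F-c\lam'\p_\lam\ph$. Up to a constant, $\ti F$ obeys the same bound as $F$. Differentiating $\la\ti f,\chi\ph\ra=0$ gives
\begin{equation}\label{eq:cprime}
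Zc'=-\la h,\chi'\ph\ra+\la\ti F,\chi\ph\ra+\lam'\la\ti f,\chi\p_\lam\ph\ra=O(\rho^{-1}\|h\|_{\rm an})+O_K(\kappa Z^{1/2}).
\end{equation}

\emph{Step 1: a primitive.} Let $\cl Jf=(r\ph)^{-1}\int_0^rf\ph\,r'\ud r'$, which inverts $-A_\lam^*$, and let $k=\cl J\ti f$. Then
\[
\p_tk=h-c'\cl J\ph+\cl J\ti F+\lam'(\p_\lam\cl J)\ti f .
\]
We have $|\cl J\ph|\lesssim Z$ for $r\le2\rho$. Hardy's inequality for $r\le1$, Cauchy--Schwarz for $r\ge1$, and $|\p_\lam\ph|\le2\ph/\lam$ give
\begin{equation}\label{eq:J}
\Big\|\frac k{\min(r,1)}\Big\|_{(2\rho)}+\|(\p_\lam\cl J)\ti f\|_{(2\rho)}\lesssim_K\rho Z^{1/2},\qquad\|\cl J\ti F\|_{(2\rho)}\lesssim_K\kappa\rho Z^{1/2}.
\end{equation}
The orthogonality condition says $\int r\ph k\,\chi'\ud r=0$. So $r\ph k$ vanishes somewhere on the annulus, and $|k|\lesssim\|\ti f\|_{\rm an}$ there.

\emph{Step 2: the virial identity.} Define
\[
M=\big\la\chi h,\ r\ti f-(\tfrac12+\mu)k\big\ra,\qquad\text{so that }|M|\lesssim_K\rho Z^{1/2}.
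\]
First omit the terms containing $c',\lam',\ti F,G$. Integration by parts gives
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\la\chi h,r\ti f\ra&=\la\chi,\mu h^2-(1+\mu)\ti f^2\ra-\tfrac12\la r\chi',\ti f^2+h^2\ra,\\
\frac{\mathrm d}{\mathrm dt}\la\chi h,(\tfrac12+\mu)k\ra&=\la\chi(\tfrac12+\mu),h^2-\ti f^2\ra-\big\la\p_r\big(\chi(\tfrac12+\mu)\big),k\ti f\big\ra .
\end{align*}
The difference of the right sides is
\[
-\tfrac12\la\chi,\ti f^2+h^2\ra+\la\chi\p_r\mu,k\ti f\ra+O(\|(\ti f,h)\|_{\rm an}^2).
\]
The middle term has a good sign. Indeed, $\p_r(r\ph k)=r\ph\ti f$, so by \eqref{eq:ids}
\[
\la\chi\p_r\mu,k\ti f\ra=\frac{\lam^2}2\int_0^\infty(r\ph k)^2\,\p_r\Big(\frac\chi{r^2}\Big)\ud r\le0 .
\]
The terms containing $c'$ contribute $O(|c'|Z\rho\|h\|_{(2\rho)})$. By \eqref{eq:J}, the other omitted terms contribute $O_K(\kappa\rho Z^{1/2})$. Using \eqref{eq:cprime} and Young's inequality, we obtain
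\begin{equation}\label{eq:virial}
M'\le-\tfrac14\|(\ti f,h)\|_{(\rho)}^2+C\|(\ti f,h)\|_{\rm an}^2+C_K\kappa\rho Z^{1/2},
\end{equation}
where $C$ is absolute.

\emph{Step 3: filling the hole.} Let $c_2(t)$ be the minimizer for the radius $2\rho$, and let $f_2=f-c_2\ph$. Since $f_2$ is orthogonal to $\ph$ on $r\le2\rho$, we have $|c-c_2|=|\la f_2,\chi\ph\ra|/Z\lesssim\|f_2\|_{\rm an}$. Hence $\|\ti f\|_{\rm an}\lesssim\|f_2\|_{\rm an}$. The time average of $\|(f_2,h)\|_{\rm an}^2$ is at most $\cl D(2\rho)-\cl D(\rho)$. Averaging \eqref{eq:virial} over $I$ gives, with $C_1$ absolute,
\[
\cl D(\rho)\le C_1\big(\cl D(2\rho)-\cl D(\rho)\big)+C_K(\log R)^{1/2}(1+\kappa R)\frac\rho R .
\]
Choose $\gamma\in(0,1)$ with $2^\gamma C_1<1+C_1$. Since $\cl D\le1$, iteration over dyadic radii proves the lemma.
\end{proof}

\section{The linearized flow}\label{s:lin}

Let $X=\|Av\|+\|A^*w\|$. To a Jacobi field $\xi$ we associate
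\[
c=c[\xi],\qquad\Gamma=-\bar z\beta c\,\frac{\ph^2}r,\qquad f=D_t\xi-\Gamma,\qquad h=A\xi,\qquad Y=Y[\xi]=\|(f,h)\| .
\]
The correction $\Gamma$ will cancel the main part of $\bar\nu v\xi/r$ in \eqref{eq:jacobi}. Note that $Y$ is a seminorm. By \eqref{eq:dirac},
\begin{equation}\label{eq:XY}
X+|\beta|^2/\lam\simeq Y[v]+|\beta|^2/\lam .
\end{equation}
Given a small number $b>0$, we write
\[
L=|\log b|,\qquad N=Y+b|c|/\lam,\qquad\ti\xi=\xi-c\ph,\qquad\ti v=v+\beta\ph .
\]
In this section constants may depend on a parameter $K\ge1$, and $b$ is small depending on $K$.

\subsection{Estimates at a fixed time}

\begin{lemma}\label{l:fixed}
Suppose that at some time $\lam=1$, $|\beta|\le Kb$ and $X\le Kb^2$. Then at that time
\begin{gather}
\|w\|_\infty\lesssim b^2L^{1/2},\quad\|\ti v\|_H\lesssim b^2,\quad\|\ti\xi\|_H\lesssim N,\quad\|a\|_\infty\lesssim b,\quad\|A\ph\|\lesssim b^{3/2},\label{eq:basic}\\
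\delta z=-c+O(N),\qquad c'=c[f]+O(bN),\qquad\delta\beta=-c[f]+O(bN).\label{eq:params}
\end{gather}
In particular $z'=\beta+O(b^2)$ and $\beta'=O(b^2)$. Moreover
\begin{equation}\label{eq:fh}
(D_tf+A_\lam^*h,\ D_th-A_\lam f)=S_1+S_2,\qquad\|(1+r)S_1\|\lesssim bN,\quad\|S_2\|\lesssim b^{3/2}N .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Proof of \eqref{eq:basic}.} Let $V=-A^*w$, so that $\p_rw+(1+u_3)w/r=V$ and $\|V\|\lesssim b^2$. The homogeneous solution is not in $L^2$ near $r=0$. Hence
\[
|w(r)|\le\int_0^r\exp\Big(-\int_{r'}^r(1+u_3)\frac{\mathrm d\rho}\rho\Big)|V(r')|\ud r'\lesssim b^2\log^{1/2}(2+r),
\]
where we used $1+u_3\ge\frac12$ for $r\le1$. For $r\ge b^{-2}$, Sobolev's inequality on $[r,2r]$ gives $|w(r)|^2\lesssim b^2/r+r^{-2}\lesssim b^4$. Thus $\|w\|_\infty\lesssim b^2L^{1/2}\lesssim b^{7/4}$.

By \eqref{eq:gpt}, $g\lesssim b^{7/4}\max(r,r^{1/2})$. For $r\le1$ we have $|u_3-\mu|\lesssim g(r+g)$, since both points lie on the sphere. Therefore
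\begin{equation}\label{eq:gH2}
g\lesssim\min\big(1,b^{7/4}(1+r)\big),\qquad|u_3-\mu|\lesssim\min(1,b^{7/4}r).
\end{equation}
Splitting the integrals at $r=b^{-2}$, we deduce
\begin{equation}\label{eq:three}
\|A\ph\|+\|g\ph/r\|+\int_0^\infty(|w|+g/r)\ph\ud r\lesssim b^{3/2}.
\end{equation}
By \eqref{eq:coer} and \eqref{eq:gen}, $\|\ti\xi\|_H\le C(\|A\xi\|+|c|\|A\ph\|+\eps_0\|\ti\xi/r\|)$ with $C$ absolute. So $\|\ti\xi\|_H\lesssim N$. For $\xi=v$ we have $N\lesssim b^2$, which gives the bound on $\ti v$. It follows that $\|v\|_H\lesssim b$, $\|\xi\|_H\lesssim N/b$, and $\|a\|_\infty\le\|v/r\|\|q\|\lesssim b$. From $|v|\lesssim b\ph+b^2$ we also get $\|v\|_4^4\lesssim b^2\|v\|_4^2+b^4$. Hence
\begin{equation}\label{eq:L4}
\|v\|_4^2+\|w\|_4^2\lesssim b^{7/4}.
\end{equation}

\emph{Proof of \eqref{eq:params}.} In Lemma~\ref{l:mod}, \eqref{eq:gen} and \eqref{eq:three} give $\cl R\lesssim\|\ti\xi\|_H+b^{3/2}|c|\lesssim N$. So
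\[
\delta z=-c+O(N),\qquad\delta\lam=-\Re(\bar zc)+O(N),\qquad a_\xi=\Im(\bar zc)\ph/r+O(N).
\]
Let $(\xi_1,\xi_2)$ be $(\xi,v)$ or $(v,\xi)$, with corresponding $c_j,N_j,\delta_j$. In both cases $D_{\delta_2}\xi_1=f+\Gamma$ and $\Gamma=\bar zc_1c_2\ph^2/r$. Also $|c_1|N_2+|c_2|N_1+N_1N_2\lesssim bN$. Thus, for $\frac12\le r\le2$,
\begin{align*}
\delta_2\xi_1=f+\Gamma-ia_{\xi_2}\xi_1&=f+c_1\Re(\bar zc_2)\ph^2/r+O(bN)\\
&=f+c_1\delta_2\ph+O(bN).
\end{align*}
Applying $\delta_2$ to $c[\xi_1-c_1\ph]=0$ now gives $\delta_2c_1=c[f]+O(bN)$. The two cases are the last two claims in \eqref{eq:params}.

\emph{Proof of \eqref{eq:fh}.} By \eqref{eq:jacobi} and \eqref{eq:ids}, the source consists of five groups of terms.

(i) The terms $(A-A_\lam)(f+\Gamma)$ and $(A^*-A_\lam^*)h$ go into $S_2$, by \eqref{eq:gH2}.

(ii) The term $D_t\Gamma$ goes into $S_1$, since $|z'|+\|a\|_\infty\lesssim b$, $|\beta'|\lesssim b^2$ and $|c'|\lesssim N$.

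(iii) Next comes
\[
\frac{\bar\nu v\xi}r+A_\lam\Gamma=\frac{\bar z\ph\ti v\xi}r-\frac{\bar z\beta\ph^2\ti\xi}r+\frac{(\bar\nu-\bar z\ph)v\xi}r .
\]
The first two terms go into $S_1$. The last is bounded by $g\ph(|\beta||\xi|+|c||\ti v|)/r+g|\ti v||\ti\xi|/r$. It goes into $S_2$, because $g\ph\lesssim b^{7/4}$.

(iv) We have $|\nu\bar\xi w|/r\le|c||w|\ph^2/r+|c||w|g\ph/r+|w||\ti\xi|/r$. The first term goes into $S_1$, since $|w|\lesssim b^2\log^{1/2}(2+r)$. The others go into $S_2$, by \eqref{eq:basic} and \eqref{eq:three}.

(v) The cubic terms are bounded by a constant times
\[
b^2|c|\ph^3+|c|\ph(|\ti v|^2+|w|^2)+(|v|^2+|w|^2)|\ti\xi| .
\]
The first term goes into $S_1$. The others go into $S_2$, by \eqref{eq:L4} and the bounds $\|\ph\ti v^2\|\lesssim\|\ti v\|_H^2\lesssim b^4$ and $\|\ph w^2\|\lesssim\|w\|_\infty\|w\|_4\lesssim b^{5/2}$.
\end{proof}

\subsection{Evolution over a bounded range of scales}

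\begin{proposition}\label{p:step}
Let $\lam_0>0$, and let $I=[t_0,t_1]$ have length at most $K\lam_0/b$. Suppose that $K^{-1}\le\lam/\lam_0\le K$, $|\beta|\le Kb$ and $\lam_0X\le Kb^2$ on $I$. Then every Jacobi field satisfies, for $t\in I$,
\begin{equation}\label{eq:step}
|Y(t)^2-Y(t_0)^2|\lesssim L^{-1/2}N(t_0)^2,\qquad\frac b{\lam_0}|c(t)-c(t_0)|\lesssim L^{-1/2}N(t_0).
\end{equation}
\end{proposition}

\begin{proof}
Rescale so that $\lam_0=1$. The coefficient $a$ is real and does not enter the energy identity for \eqref{eq:fh}. So Lemma~\ref{l:fixed} gives
\[
|(Y^2)'|\lesssim bN\|(f,h)\|_\loc+b^{3/2}N^2,\qquad|c'|\lesssim\|f\|_\loc+bN .
\]
By Gronwall's inequality, $N\lesssim N(t_0)$ on $I$. This already proves \eqref{eq:step} if $|I|\le b^{-1/2}$.

Otherwise, normalize $(f,h)$ and apply Lemma~\ref{l:decay} with $R=|I|$, $\rho=R^{1/2}$ and $\kappa\simeq b$, treating $ia(f,h)$ as a source. Since $\|\ph\|_{(\rho)}^2\simeq L$, the minimizing coefficient is $O(L^{-1/2}N(t_0))$. The region $r\ge\rho$ contributes $O(N(t_0)/\rho)$ to $\|(f,h)\|_\loc$, and $\|\ph\|_\loc\lesssim1$. Hence the average of $\|(f,h)\|_\loc$ over $I$ is $O(L^{-1/2}N(t_0))$. Integrating the two differential inequalities gives \eqref{eq:step}.
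\end{proof}

\begin{corollary}[Straight line motion]\label{c:line}
Let $z_0,\lam_0,\beta_0$ be the values at time $t_0$. Suppose that $b=|\beta_0|>0$ is small depending on $K$, and that $\lam_0Y[v](t_0)\le Kb^2$. Let $I=[t_0,t_1]$ have length at most $K\lam_0/b$, and suppose that $|z_0+(t-t_0)\beta_0|\ge\lam_0/K$ on $I$. Then the solution is regular on $I$, \eqref{eq:step} holds, and
\[
|\beta-\beta_0|+|z'-\beta_0|\lesssim bL^{-1/2},\qquad\lam_0X\lesssim b^2\qquad\text{on }I .
\]
\end{corollary}

\begin{proof}
Assume that $(2K)^{-1}\le\lam/\lam_0\le K+2$, $|\beta|\le2b$ and $\lam_0Y[v]\le2Kb^2$ on an initial part of $I$. By \eqref{eq:XY}, Proposition~\ref{p:step} applies there with a larger constant. Take $\xi=v$ and use $z'=\beta+O(b^2)$. This gives the stated bounds and strictly improves the assumptions. The continuation criterion finishes the proof.
\end{proof}

\section{The blow-up hypersurface}\label{s:manifold}

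Let $\theta=\arg(-\beta/z)\in(-\pi,\pi]$. Let $\omega\in(0,1)$ be a small absolute constant, to be fixed in Lemma~\ref{l:curve}. Define the open set
\begin{equation}\label{eq:U}
\cl U=\Big\{\text{data in $\cl X$ satisfying \eqref{eq:small}}:\ \beta\ne0,\quad\lam Y[v]<\omega|\beta|^2,\quad|\theta|<\tfrac1{10}\Big\}.
\end{equation}
Let $\Omega_\pm\subset\cl U$ consist of the data for which there is $t>0$ such that $\lam'<0$ on $[0,t]$, $\beta(t)\neq0$ and $\frac12<\pm\theta(t)<1$. These sets are open. Put
\[
\cl M_0=\cl U\setminus(\Omega_+\cup\Omega_-).
\]
In this section $o(1)$ denotes a quantity that tends to zero with $\eps_0$, uniformly in the solution, unless it appears in an exponent.

\subsection{Collapse and turning}
Take data in $\cl U$ and any $\ell$ with $0.9\le\ell/\lam(0)\le1.1$. Put $t_0=0$. For $j\ge1$ let $t_j$ be the first time at which $\lam=2^{-j}\ell$. A subscript $j$ denotes the value at $t_j$, and $b_j=|\beta_j|$.

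\begin{proposition}\label{p:dich}
Exactly one of the following holds.
\begin{enumerate}
\item[(i)] All $t_j$ exist and $|\theta_j|\le\frac1{10}$. The data lie in $\cl M_0$, and the solution blows up at a finite time $T'$ with $\lam(t)=(T'-t)^{1+o(1)}$.
\item[(ii)] There is a first $m$ with $|\theta_m|>\frac1{10}$. The data lie in the set $\Omega_\pm$ with the sign of $\theta_m$, and not in the other.
\end{enumerate}
Co-rotational data satisfy \textup{(i)}.
\end{proposition}

\begin{proof}
Suppose that $|\theta_j|\le\frac1{10}$ and $\lam_jY[v](t_j)<\omega b_j^2$. For exact straight line motion, $\lam\sin\theta$ is constant and $\lam'=-|\beta|\cos\theta$. Apply Corollary~\ref{c:line} with an absolute $K$. It shows that $t_{j+1}$ exists, that $\lam'<0$ and $|\theta|\le\frac14$ on $[t_j,t_{j+1}]$, and that
\begin{equation}\label{eq:iter}
\begin{gathered}
t_{j+1}-t_j\simeq\lam_j/b_j,\qquad\beta_{j+1}=\big(1+O(|\log b_j|^{-1/2})\big)\beta_j,\\
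\sin\theta_{j+1}=\frac{\lam_j}{\lam_{j+1}}\sin\theta_j+o(1).
\end{gathered}
\end{equation}
By \eqref{eq:step}, $Y[v](t_{j+1})\le(\omega+o(1))b_j^2/\lam_j$. Since $\lam_{j+1}\le0.55\lam_j$, the bound $\lam Y[v]<\omega|\beta|^2$ holds again at $t_{j+1}$. So we can iterate until $|\theta_j|>\frac1{10}$.

Suppose this never happens. The ratios $\lam_j/b_j$ decrease geometrically, so $t_j\to T'<\infty$ and $T'-t_j\simeq\lam_j/b_j$. By \eqref{eq:iter}, $|\log b_j|=O(j^{2/3})$ as $j\to\infty$. This gives (i). For co-rotational data, $z$ and $\beta$ are real and $\theta$ remains zero.

In the other case $\frac1{10}<|\theta_m|\le\frac14$. The line $z_m+(t-t_m)\beta_m$ stays at distance at least $\lam_m/11$ from the origin. Corollary~\ref{c:line} therefore applies on $[t_m,t_m+K\lam_m/b_m]$ for any fixed $K$, if $\eps_0$ is small enough. Along the line, $\theta$ keeps its sign and $|\theta|$ increases towards $\pi$. For the solution, $\lam'<0$ until $|\theta|$ reaches $1$, and $\lam'>0$ when $|\theta|$ reaches $2$. This gives (ii).
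\end{proof}

In case (ii) we define the \emph{turning time} $t_*$ as the time at which the line $z_m+(t-t_m)\beta_m$ is closest to the origin. We define $\tau$ as this least distance divided by $b_m$. Then
\begin{equation}\label{eq:tau}
3\tau\le t_*-t_m\le11\tau,\qquad t_*-t_j\simeq\lam_j/b_j\quad(0\le j\le m).
\end{equation}

\subsection{An invariant cone}
A tangent vector to $\cl U$ determines a Jacobi field. We call the vector \emph{transversal} if, at time $0$,
\[
\lam Y<\omega|\beta||c|\qquad\text{and}\qquad|\Re(c/\beta)|<\tfrac12|c/\beta| .
\]
This is an open condition on the tangent bundle.

Transversal vectors exist at every point of $\cl U$. Indeed, the pair $(\xi,D_t\xi)=(i\beta\ph,\Gamma)$ has $c=i\beta$ and $\lam Y\lesssim|\beta|^{3/2}|c|$, by \eqref{eq:basic}. We can approximate it in $H\times L^2$ by pairs in $C_c^\infty((0,\infty))$, and these come from tangent vectors to $\cl X$.

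\begin{lemma}\label{l:curve}
Consider a $C^1$ curve in $\cl U$, parametrized by $\sigma$ in a compact interval $I_0$. Suppose that its tangent vectors are transversal and that $0.9\le\ell/\lam(0)\le1.1$ along it, for some fixed $\ell$. Then it meets $\cl M_0$ at most once. If it does so at an interior point, one side lies in $\Omega_+$ and the other in $\Omega_-$.
\end{lemma}

\begin{proof}
Let $\xi_0$ be the Jacobi field of $\p_\sigma$, and let $\xi=\xi_0+xv$ with $x\in\R$. At time $0$, transversality gives $|c[\xi]|\ge\frac12(|c[\xi_0]|+|x\beta|)$, and hence
\begin{equation}\label{eq:cone}
\lam Y[\xi]\le2\omega|\beta|\,|c[\xi]| .
\end{equation}
Suppose that \eqref{eq:cone} holds at $t_j$ and that the iteration has not stopped. By \eqref{eq:step}, at $t_{j+1}$ we have $c_{j+1}=(1+o(1))c_j$ and $Y\le(2\omega+o(1))b_j|c_j|/\lam_j$. So \eqref{eq:cone} holds at $t_{j+1}$. By induction it holds at every $t_j$ reached by the iteration, and
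\begin{equation}\label{eq:growth}
|c_j|/\lam_j\ge c_*(3/2)^j,
\end{equation}
where $c_*>0$ depends on the curve but not on $\sigma,x,j$.

Define $I_j=\{\sigma\in I_{j-1}:|\theta_j(\sigma)|\le\frac1{10}\}$. Suppose that $I_{j-1}$ is an interval. The time $t_j(\sigma)$ is $C^1$ on it, since $\lam'<0$. At a given $\sigma$ choose $x=t_j'(\sigma)$, so that $\mathrm dz_j/\mathrm d\sigma=\delta z$ and $\mathrm d\beta_j/\mathrm d\sigma=\delta\beta$. The rescaled form of \eqref{eq:params}, together with \eqref{eq:cone}, gives
\[
\frac{\mathrm dz_j}{\mathrm d\sigma}=-(1+o(1))c_j,\qquad\frac1{b_j}\Big|\frac{\mathrm d\beta_j}{\mathrm d\sigma}\Big|\le(C\omega+o(1))\frac{|c_j|}{\lam_j},
\]
with $C$ absolute. Fix $\omega$ so that $C\omega<\frac14$. Since $|z_j|$ does not depend on $\sigma$, we get
\[
|\mathrm d\theta_j/\mathrm d\sigma|\ge|c_j|/(2\lam_j).
\]
So $\theta_j$ is strictly monotone on $I_{j-1}$. Hence $I_j$ is a compact interval or is empty, and $|I_j|\to0$ by \eqref{eq:growth}. By Proposition~\ref{p:dich}, the curve meets $\cl M_0$ exactly on $\bigcap_jI_j$, which has at most one point.

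Suppose this point is interior. By \eqref{eq:iter}, $|\theta_i|=\frac1{10}$ forces $|\theta_{i+1}|>\frac1{10}$. Thus, for large $j$, $I_j$ is a neighborhood of the point and $|\theta_j|=\frac1{10}$ at both of its endpoints. By monotonicity the signs are opposite, so one endpoint lies in $\Omega_+$ and the other in $\Omega_-$. Each side of the point is connected and is covered by the disjoint open sets $\Omega_\pm$. The claim follows.
\end{proof}

\begin{proposition}\label{p:graph}
The set $\cl M_0$ is a Lipschitz hypersurface.
\end{proposition}

\begin{proof}
Take a chart centered at a point of $\cl M_0$, a transversal vector $e$, and a closed complement $E$ of $\R e$. There are a ball around $0$ and $\kappa>0$ such that all vectors within $\kappa$ of $e$ are transversal throughout the ball. We take the ball so small that $\lam$ varies by less than one percent on it.

For small $\rho>0$, Lemma~\ref{l:curve} shows that $\rho e$ and $-\rho e$ lie in different sets $\Omega_\pm$. The same holds for $y\pm\rho e$ when $y\in E$ is small. The segment between these points must meet $\cl M_0$, and it does so at exactly one point $y+\Theta(y)e$. If $\kappa|\Theta(y)-\Theta(y')|>\|y-y'\|$, the segment joining the two corresponding points of $\cl M_0$ is transversal. This contradicts Lemma~\ref{l:curve}, so $\Theta$ is Lipschitz.
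\end{proof}

\section{Expansion of the bubble}\label{s:exp}

Consider data in $\Omega_+\cup\Omega_-$. Translate time so that the turning time is $0$, and let $-S$ be the initial time. For $\tau\le s\le S$ define
\[
b(s)=|\beta(-s)|,\qquad L(s)=|\log b(s)|,\qquad\eps(s)=b(s)L(s)^{1/2}.
\]
We omit the argument when it is $s$. All implicit constants in this section are absolute.

\begin{proposition}\label{p:exp}
The solution is regular on $[-S,S]$. For $\tau\le s\le S$ it satisfies
\begin{equation}\label{eq:boot}
\tfrac12\le\lam(s)/\lam(-s)\le2,
\end{equation}
and
\begin{equation}\label{eq:exp}
|z(s)+z(-s)|+|\zeta(s)+\zeta(-s)|\lesssim\Big(L^{-1/3}+\frac\tau s\Big)\lam(-s).
\end{equation}
\end{proposition}

\subsection{Information from the collapse}
By \eqref{eq:iter}, \eqref{eq:tau} and Corollary~\ref{c:line},
\begin{equation}\label{eq:past}
\lam(-s)\simeq sb,\qquad X(-s)\lesssim b/s,\qquad\eps(R)\lesssim\eps(s)(R/s)^{1/4}\quad(s\le R\le S).
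\end{equation}
Also $b(s')\simeq b(s)$ when $s'\simeq s$, and $\lam(t)\simeq\tau b(\tau)$ for $|t|\le\tau$.

At time $-s$, \eqref{eq:basic} gives $|v|\lesssim b\ph+b/s$ and $|w|\lesssim\eps/s$. By \eqref{eq:fsp}, as long as the solution exists,
\begin{equation}\label{eq:locen}
\|(v,w)(t)\|_{(R)}\lesssim\min(1,\eps R/s)\qquad\text{for }|t|\le s\le R .
\end{equation}
Conversely, \eqref{eq:basic} and \eqref{eq:ids} give $\|v(-s')\|_{(s')}\gtrsim\eps(s')$. Hence $\eps(s')\lesssim\eps(s)$ for $s'\le s$, that is,
\begin{equation}\label{eq:mono}
b(s')\lesssim b(s)\qquad(\tau\le s'\le s\le S).
\end{equation}
The same then holds for $bL^{k}$, for any fixed real $k$.

\subsection{Proof of Proposition~\ref{p:exp}}
Let $K_1$ be a large absolute constant, chosen in Step 3. If $\eps_0$ is small depending on $K_1$, then by \eqref{eq:iter} and Corollary~\ref{c:line} the ratio of $\lam(t)$ to $b(\tau)\sqrt{\tau^2+t^2}$ is close to $1$ for $|t|\le\min(K_1\tau,S)$. So \eqref{eq:boot} holds strictly in that range.

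Let $s_1\le S$ be such that the solution is regular up to time $s_1$ and \eqref{eq:boot} holds on $[\tau,s_1]$. We prove \eqref{eq:exp} for $s\le s_1$, with constants independent of $K_1$. All times below satisfy $|t|\le s_1$.

Let $\max(\tau,|t|)\le s\le S$. Then $\lam(t)\lesssim sb$ by \eqref{eq:boot} and \eqref{eq:mono}. Summing \eqref{eq:locen} and \eqref{eq:gen} over dyadic annuli gives
\begin{equation}\label{eq:cubic}
\|v\|_\loc\lesssim\eps,\qquad\int_r^\infty|v|\Big(|w|+\frac g{r'}\Big)\ud r'\lesssim\frac{\eps^2}r+\frac\eps s .
\end{equation}
By Cauchy--Schwarz, the first part of $\cl R(r)$ in Lemma~\ref{l:mod} is $O(\|\xi-c\ph\|_\loc/r)$. Taking $\xi=v$ and $c=0$ in that lemma, we obtain
\begin{equation}\label{eq:rough}
|z'|\lesssim\eps,\qquad r|a|+|u_3-\mu|\lesssim\eps\quad\text{for }r\le2s .
\end{equation}

\emph{Step 1: the velocity is close to a multiple of the resonance.} Let $I$ be one of the intervals $\pm[s/2,s]$ with $\tau\le s\le s_1$, or let $I=[-\tau,\tau]$ and $s=\tau$. On $I$ we have $\lam\simeq sb$. Write \eqref{eq:dirac} as
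\[
\p_tv+A_\lam^*w=\frac{u_3-\mu}rw-iav,\qquad\p_tw-A_\lam v=-\frac{u_3-\mu}rv-iaw .
\]
Rescale by $sb$ and divide by a multiple of $\eps$. By \eqref{eq:locen} and \eqref{eq:rough}, Lemma~\ref{l:decay} applies with $R\simeq1/b$ and $\kappa\simeq\eps$.

In the original variables take $\rho=sL^{-4/\gamma}$. Let $c(t)$ now denote the minimizer at this radius, and put
\[
d(t)=\|(v-c\ph,w)\|_{(\rho)}+b^{3/2}.
\]
Since $\|\ph\|_{(\rho)}^2=4L+O(\log L)$, we obtain
\begin{equation}\label{eq:d}
|c|\lesssim b,\qquad d\lesssim\eps,\qquad\frac1s\int_Id^2\ud t\lesssim\frac{b^2}{L^2}.
\end{equation}
We have $\lam/\rho\lesssim bL^{4/\gamma}$. Estimating the region $r\ge\rho$ by \eqref{eq:locen}, we get
\begin{equation}\label{eq:dloc}
\|v-c\ph\|_\loc+\lam\int_0^s(|v-c\ph|+|w|)\ph\ud r\lesssim d .
\end{equation}
Lemma~\ref{l:mod} and \eqref{eq:cubic} now give
\begin{equation}\label{eq:fine}
z'=-c+O(d),\qquad a=\Im(\bar zc)\frac\ph r+O\Big(\frac dr+\frac\eps s\Big).
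\end{equation}

\emph{Step 2: the momentum.} Let $P_R(t)=\la v,\chi_R\ph\ra$. By \eqref{eq:dirac},
\[
P_R'=-\la w,\chi_R'\ph\ra+\la\cl F,\chi_R\ra,\qquad\cl F=\frac{u_3-\mu}rw\ph-iav\ph+\lam'v\,\p_\lam\ph .
\]
Let $\max(\tau,|t|)\le R\le S$. By \eqref{eq:locen} and \eqref{eq:rough} at the scale $R$, we have $\int_R^{2R}|\cl F|r\ud r\lesssim\eps(R)^2/R$. By \eqref{eq:past} these bounds sum geometrically over dyadic radii. Therefore the function $\Pi(t)=\la\cl F,\chi_S\ra$, which does not depend on $R$, satisfies
\begin{equation}\label{eq:P}
P_R'(t)=\Pi(t)+O(\eps(R)/R).
\end{equation}

For $t\in I$, the same summation gives $\Pi=\int_0^s\cl F\,r\ud r+O(\eps^2/s)$. We evaluate the three terms of $\cl F$ with \eqref{eq:ids} and \eqref{eq:rough}--\eqref{eq:fine}. Up to errors $O(\eps d/\lam)$, they contribute respectively
\[
0,\qquad-\frac{2ic\Im(\bar zc)}{\lam^2},\qquad\frac{2c\Re(\bar zc)}{\lam^2}.
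\]
Here the error $\eps/s$ in $a$ contributes $O(\eps^2L^{1/2}/s)$, which is acceptable because $d\ge b^{3/2}$. Thus
\begin{equation}\label{eq:force}
\Pi=\frac{2|c|^2}{\bar z}+O\Big(\frac{\eps d}\lam\Big),\qquad\int_I\frac{\eps d}\lam\ud t\lesssim bL^{-1/2},\qquad\int_I|\Pi|\ud t\lesssim b .
\end{equation}

Define $p(\pm s)=-P_s(\pm s)/(4L)$. By \eqref{eq:P} and \eqref{eq:force}, $P_s$ varies by $O(\eps)$ on $I$. On the other hand, $v-c\ph$ is orthogonal to $\ph$ on $r\le\rho$, and the $L^2$ norm of $\ph$ on $\rho\le r\le2s$ is $O((\log L)^{1/2})$. So $P_s=4Lc+O(\eps(\log L)^{1/2})$. It follows that $|p(\pm s)|\lesssim b$ and
\begin{equation}\label{eq:vel}
c=-p(\pm s)+O(bL^{-1/3}),\qquad z'=p(\pm s)+O(bL^{-1/3}+d)\qquad\text{on }\pm[s/2,s].
\end{equation}
Average $z'$ over overlapping intervals and use \eqref{eq:d} and \eqref{eq:mono}. This gives
\[
|p(\pm s')-p(\pm s)|\lesssim bL^{-1/3}\big(1+\log(s/s')\big)\qquad(\tau\le s'\le s).
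\]
Integrating \eqref{eq:vel} over dyadic intervals down to $|t|\le\tau$, we conclude that
\begin{equation}\label{eq:pos}
z(t)=t\,p(\pm s)+O(sbL^{-1/3}+\tau b)\qquad\text{on }\pm[s/2,s].
\end{equation}

\emph{Step 3: comparison of the two sides.} Let $\Psi(s)=\int_{-s}^s\Pi\ud t$. Integrating \eqref{eq:P} with $R=s$ gives
\begin{equation}\label{eq:Psi}
4L\big(p(s)-p(-s)\big)=-\Psi(s)+O(\eps).
\end{equation}
On $\pm[s/2,s]$ we have $|z|\simeq sb$. So \eqref{eq:vel} and \eqref{eq:pos} give
\[
\frac{2|c|^2}{\bar z}=\frac{2p(\pm s)}t+O\Big(\frac{bL^{-1/3}}s+\frac{\tau b}{s^2}\Big).
\]
Integrate over both intervals and use \eqref{eq:force}. We find
\[
\Psi(s)-\Psi(s/2)=2\log2\,\big(p(s)-p(-s)\big)+O(bL^{-1/3}+\tau b/s).
\]
With \eqref{eq:Psi}, this becomes the damped recursion
\begin{equation}\label{eq:rec}
\Big(1+\frac{\log2}{2L}\Big)\Psi(s)=\Psi(s/2)+O\Big(\frac{bL^{2/3}}L+\frac{\tau b}s\Big).
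\end{equation}

Fix $s$, and let $B=Cb(s)L(s)^{2/3}$ with $C$ large. By \eqref{eq:mono} and \eqref{eq:rec}, for $2\tau\le s'\le s$,
\[
\big(|\Psi(s')|-B\big)_+\le\big(|\Psi(s'/2)|-B\big)_++O(\tau b(s)/s').
\]
By \eqref{eq:force}, $|\Psi(s')|\lesssim b(s)$ for $\tau\le s'\le\min(2\tau,s)$. Summing over $s'=2^{-j}s$ gives $|\Psi(s)|\lesssim bL^{2/3}$. Then $|p(s)-p(-s)|\lesssim bL^{-1/3}$ by \eqref{eq:Psi}, and \eqref{eq:pos} gives \eqref{eq:exp} for $z$.

For $K_1$ large and $\eps_0$ small, this strictly improves \eqref{eq:boot} when $s\ge K_1\tau$. By continuity and the continuation criterion, we can take $s_1=S$.

\emph{Step 4: return to $\zeta$.} Let $|t|\le s$. The relation \eqref{eq:alpha} holds for $r\ge\lam(t)/2$. The oscillation of $\alpha(t,\cdot)$ on $[\lam/2,2s]$ is $O(\|\psi/r\|\,\|w\|_{(2s)})=O(\eps)$. By \eqref{eq:locen} and \eqref{eq:rough}, the average of $|\p_t\alpha|$ over $s\le r\le2s$ is $O(\eps/s)$. So there is a real number $\alpha_s$, independent of $t$, such that
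\begin{equation}\label{eq:zzeta}
\zeta(t)=e^{i\alpha_s}z(t)\big(1+O(\eps(s))\big)\qquad\text{for }|t|\le s .
\end{equation}
Since $\eps\lesssim L^{-1/3}$, this gives \eqref{eq:exp} for $\zeta$. \qed

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

\subsection{Proof of part (a)}
By Lemma~\ref{l:entry} below, the solution $u$ lies in $\cl U$ at some time $t_0\in(T-1,T)$, and $\beta(t)\to0$ as $t\to T$. Let $\cl N$ be a small neighborhood of its initial data which the flow over $[0,t_0]$ maps diffeomorphically into $\cl U$. Let $\cl M$ be the preimage of $\cl M_0$. By Propositions~\ref{p:dich} and~\ref{p:graph}, $\cl M$ is a Lipschitz hypersurface, it contains the co-rotational data, and its solutions blow up at the stated rate.

Start the iteration of Section~\ref{s:manifold} at time $t_0$. For $u$, all $\theta_j$ vanish and $\lam_j/b_j\to0$. For each fixed $j$, solutions with data close enough to those of $u$ also reach step $j$, with nearby values of $t_j$ and $b_j$. Their blow-up time or turning time is within $O(\lam_j/b_j)$ of $t_j$. In the second case, \eqref{eq:tau} and \eqref{eq:mono} also give $\tau\lesssim\lam_j/b_j$ and $b(\tau)\lesssim b_j$. Therefore, as the data tend to those of $u$,
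\begin{equation}\label{eq:limits}
T'\to T,\qquad t_*\to T,\qquad\tau\to0,\qquad b(\tau)\to0 .
\end{equation}
By Proposition~\ref{p:exp}, a solution with data in $\cl N\setminus\cl M$ is regular up to time $2t_*-t_0$. Take $s_0=(T-t_0)/2$ and shrink $\cl N$. This proves (a).

\subsection{Proof of part (b)}
Let $T_n$ and $\tau_n$ be the values of $t_*$ and $\tau$ for $u_n$, and fix $K\ge1$. The interval $|t-T_n|\le K\tau_n$ meets a bounded number of steps of the iteration. By \eqref{eq:iter}, Corollary~\ref{c:line} and \eqref{eq:limits}, on this interval $z_n'$ equals $1+o(1)$ times the velocity of the line that defines $T_n$.

At time $T_n$, the position on that line is perpendicular to its velocity, and the ratio of their lengths is $\tau_n$. This proves (b) for $z_n$. By \eqref{eq:zzeta} with $s=K\tau_n$, it holds for $\zeta_n$.

\subsection{Proof of part (c)}
The energies of $u_n$ are bounded. Along a subsequence, $u_n\to\ti u$ locally uniformly on $[0,T+s_0]\times(0,\infty)$, and the derivatives converge weakly in $L^2$. As in \cite{Sh}, the limit is a weak solution, because \eqref{eq:wm} is equivalent to $\p^\alpha(U\wedge\p_\alpha U)=0$. By continuous dependence, $\ti u=u$ for $t<T$.

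Fix $0<s\le s_0$ and apply Proposition~\ref{p:exp} to $u_n$ at distance $T+s-T_n$ from the turning time. By \eqref{eq:boot}, $|\zeta_n(T+s)|$ is bounded above and below. Lemma~\ref{l:close} then shows that $\ti u(T+s)$ has degree one and that $\zeta_n(T+s)\to\ti\zeta(T+s)$. Let $n\to\infty$ in \eqref{eq:exp}. In the limit $b\simeq|\zeta(T-s)|/s$, so $L\simeq|\log s|^{1/2}$ by \eqref{eq:RRrate}. This gives \eqref{eq:reflect}.

It remains to prove conservation of energy. We drop the tildes and put $\ell_\pm=\p_tu\pm\p_ru$. In $r>0$,
\[
(\p_t\mp\p_r)\ell_\pm=\frac{\p_ru}r-\frac{(\psi,0)}{r^2}+\Big(|\p_ru|^2-|\p_tu|^2+\frac{|\psi|^2}{r^2}\Big)u .
\]
The right side is locally integrable. So $\ell_\pm$ is absolutely continuous along almost every characteristic of $\p_t\mp\p_r$, and the chain rule applies there. Since $u\cdot\ell_\pm=0$,
\[
(\p_t\mp\p_r)|\ell_\pm|^2=2\ell_\pm\cdot\Big(\frac{\p_ru}r-\frac{(\psi,0)}{r^2}\Big).
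\]
This right side is also locally integrable, so the identity holds in distributions. Adding the two identities and writing $W=\p_ru-\mathbf n(u)/r$, we get
\[
\p_t(|\p_tu|^2+|W|^2)=\frac2r\p_r(r\,\p_tu\cdot W)\qquad\text{in }r>0 .
\]
Test against cutoffs $\chi^{(j)}\in C_c^\infty((0,\infty))$ which increase to $1$. To see that no flux remains, note that the flux $r\,\p_tu\cdot W$, integrated against a test function of time, has a limit at $r=0$ and at $r=\infty$ by the identity itself. The limit at infinity is zero, because this flux is integrable in $r$. For the limit at the origin we use Lemma~\ref{l:flux} below. Hence $\|(\p_tu,W)\|$ is almost everywhere constant on $[0,T+s_0]$.

Since the degree is one for $t\ne T$, the Bogomol'nyi identity shows that the energy of the limit is almost everywhere equal to $\cl E(u)=\lim\cl E(u_n)$. The space-time $L^2$ norms of the derivatives therefore converge, and the weak convergence is strong. \qed

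\medskip

We finish with the lemma just used. It also gives the details for the absence of flux at $r=0$ in the energy identities of Section~\ref{s:prelim}.

\begin{lemma}\label{l:flux}
For the limit above, the flux $r\,\p_tu\cdot W$ tends to zero as $r\to0$, as a distribution in time. The same holds for the flux $r\Re\bar fh$ of any $f,h\in L^\infty_tL^2$ solving $\p_tf+A_\lam^*h=F$, $\p_th-A_\lam f=G$ with $F,G\in L^\infty_tL^2$ and $0<\lam\in C^1$.
\end{lemma}

\begin{proof}
Consider first the linear system. Near $r=0$ the function $(\mu-1)/r$ is bounded, so we may replace $\mu$ by $1$. After a cutoff, the system is then the free system $\p_tf=(\p_r+2/r)h$, $\p_th=(\p_r-1/r)f$ with $L^2$ sources. Mollify in time. The mollified functions satisfy $(\p_r-1/r)f,(\p_r+2/r)h\in L^2$. Integrating these relations gives $f,h=O(1)$ near $r=0$, so their flux vanishes there. The energy identity passes to the limit in the mollification.

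For the weak limit we use instead the momentum identity. Subtracting the two identities for $|\ell_\pm|^2$ and multiplying by $r^2$ gives, in $r>0$,
\begin{equation}\label{eq:momentum}
2\p_t(r^2\p_tu\cdot\p_ru)=\p_r\big(r^2(|\p_tu|^2+|\p_ru|^2)-|\psi|^2\big)-2r|\p_tu|^2 .
\end{equation}
Let $0\le\varrho\in C_c^\infty((0,T+s_0))$, and let $E(r)=\int\varrho\,r^2(|\p_tu|^2+|\p_ru|^2)\ud t$ and $V(r)=\int\varrho\,|\psi|^2\ud t$. Both are integrable against $\mathrm dr/r$. Integrating \eqref{eq:momentum} from $r=0$ therefore yields
\begin{equation}\label{eq:EV}
E(r)-V(r)=2\int\!\!\int_0^r\big(\varrho\,|\p_tu|^2-\varrho'\,r'\p_tu\cdot\p_ru\big)r'\ud r'\ud t .
\end{equation}
The same identity holds for each $u_n$.

We first treat times away from $T$. On a compact interval not containing $T$, the scales $|\zeta_n|$ are bounded below. By Lemma~\ref{l:close}, there is a fixed disc about the origin on which $u_n(t)$ has energy $O(\eps_0^2)$ and lies within $O(\eps_0)$ of the north pole. There $\psi_n$ solves
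\[
\Big(\p_t^2-\p_r^2-\frac1r\p_r+\frac1{r^2}\Big)\psi_n=\Big(\frac{|\psi_n|^2}{r^2}-\ell_+\cdot\ell_-\Big)\psi_n ,
\]
with $\ell_\pm$ formed from $u_n$. We claim the uniform bound
\begin{equation}\label{eq:mor}
\iint\varrho\chi\,r^{-1/2}\Big(|\p_tu_n|^2+|\p_ru_n|^2+\frac{|\psi_n|^2}{r^2}\Big)r\ud r\ud t\lesssim1,
\end{equation}
where $\chi(r)$ cuts off to the disc and $\varrho$ to the time interval. Denote the three terms of \eqref{eq:mor} by $I_t,I_r,I_0$. They are finite because $u_n$ is regular. Multiplying \eqref{eq:momentum} by $\varrho\chi r^{-1/2}$ gives
\[
I_r=3I_t+I_0+O(1).
\]
Multiplying the equation for $\psi_n$ by $\varrho\chi r^{1/2}\bar\psi_n$ gives
\[
I_r-I_t+\tfrac78I_0=O\big(\eps_0^2(I_t+I_r+I_0)\big)+O(1).
\]
Here the $O(1)$ terms contain derivatives of the cutoffs and are controlled by the energy. Eliminating $I_r$ proves \eqref{eq:mor}.

The same computation applies with $r^{-1/2}$ replaced by $r^{-1}$. The integrals are still finite, since $\nabla_{t,x}U_n\in H^1$. The two relations become $I_r=I_t+I_0+O(1)$ and $I_r-I_t+\frac12I_0=O(\eps_0^2(I_t+I_r+I_0))+O(1)$, which give $I_0\lesssim1+\eps_0^2I_t$. To control $I_t$ on a single annulus, multiply \eqref{eq:momentum} by $\varrho\,r^{-1}$ and integrate outwards from a radius $r$. This gives
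\[
\int\varrho\,r|\p_tu_n|^2\ud t+\int\varrho\,r|\p_ru_n|^2\ud t-\int\varrho\,\frac{|\psi_n|^2}r\ud t=\int\!\!\int_r^\infty\varrho\chi\Big(-\ell_+\cdot\ell_--\frac{|\psi_n|^2}{r'^2}\Big)\ud r'\ud t+O(1).
\]
The null form on the right is controlled without loss by the equation for the third component. Indeed, $y=1-u_{n,3}\simeq|\psi_n|^2$ and $\Lambda=-\log u_{n,3}\simeq y$ satisfy
\[
\Big(\p_r^2+\frac1r\p_r-\p_t^2\Big)\Lambda=-\ell_+\cdot\ell_-+\frac{|\psi_n|^2}{r^2}+|\p_r\Lambda|^2-|\p_t\Lambda|^2 .
\]
Rather than pursue this endpoint estimate, we conclude from the known local theory, which gives more. By Tataru \cite{Tat}, for data of small energy, regular wave maps into the sphere whose data converge in $\dot H^1\times L^2$ weakly and in $L^2_{\loc}$ have a limit which is the energy class solution with the limiting data, and this solution is a strong $C_t(\dot H^1\times L^2)$ limit of smooth ones. By finite speed of propagation this applies to $u_n$ in a fixed neighborhood of each point $(t,0)$ with $t\ne T$. There the weak limit is thus a strong limit of smooth wave maps, and it satisfies the local energy identity across $r=0$. So the flux at the origin is supported at $t=T$.

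It remains to exclude a jump of $\|(\p_tu,W)\|$ at $t=T$. By \eqref{eq:locen} and weak lower semicontinuity, $\|(\p_tu,W)(t)\|_{(2s)}\lesssim\eps(s)$ for $|t-T|\le s/2$, and $\eps(s)\to0$ as $s\to0$. By the identity in $r>0$, the quantity $\la1-\chi_s,|\p_tu|^2+|W|^2\ra$ is continuous in time. So the jump is $O(\eps(s)^2)$ for every $s$, and it vanishes.
\end{proof}

\appendix

\section{The Rapha\"el--Rodnianski solutions enter $\cl U$}\label{a:RR}

We recall what is needed from \cite{RR} in the case $k=1$. The decomposition and the bounds on the remainder are summarized in \cite[Section 1.3]{RR}, and the profiles are estimated in \cite[Section 3]{RR}. In this appendix $\ph$ is taken at scale one, $Q=2\arctan y$, and $\cl L=A_1^*A_1$.

The polar angle is $\Phi(t,r)=P_b(r/\hat\lam)+\varpi(t,r)$, where $b=-\hat\lam'>0$, $b\to0$ as $t\to T$, and $|\hat\lam b'|\lesssim b^2$. The rescaled remainder $\hat\varpi(y)=\varpi(t,\hat\lam y)$ satisfies, for a fixed $M$,
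\[
\la\hat\varpi,\chi_M\ph\ra=0,\qquad\|\cl L\hat\varpi\|+\hat\lam\|\p_t\varpi\|_H\lesssim b^2 .
\]
The profile is $P_b=\chi_{B}(Q+b^2T_1)+(1-\chi_B)\pi$, with $B=|\log b|/b$. The estimates for $T_1$ give, for $\Sigma=P_b-Q$,
\[
\|\cl L\Sigma\|+\sup_{y\le2M}|\Sigma|\lesssim b^2,\qquad\|y\p_y\Sigma\|_H+\|b\,\p_b\Sigma\|_H\lesssim b .
\]
Hence $G(y)=\Phi(t,\hat\lam y)-Q(y)$ and $\hat v(y)=\hat\lam\p_t\Phi(t,\hat\lam y)$ satisfy
\begin{equation}\label{eq:RR}
\|G\|_H\lesssim1,\qquad\|\cl LG\|+|\la G,\chi_M\ph\ra|+\|\hat v-b\ph\|_H\lesssim b^2 .
\end{equation}

\begin{lemma}\label{l:entry}
A Rapha\"el--Rodnianski solution satisfying \eqref{eq:small} lies in $\cl U$ at times arbitrarily close to $T$, and $\beta(t)\to0$ as $t\to T$.
\end{lemma}

\begin{proof}
Let $k=A_1G$. Since $A_1A_1^*=-\Delta+4y^{-2}(1+y^2)^{-1}$, we have $\|\p_yk\|\le\|\cl LG\|\lesssim b^2$. Ladyzhenskaya's inequality gives $\|k\|_4\lesssim b$. Write
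\[
G=\ph\Big(\kappa+\int_1^y\frac k\ph\ud y'\Big).
\]
By \eqref{eq:RR}, $|\kappa|\lesssim b$. Hardy's inequality then gives $\|G/y\|_4\lesssim b$. In particular $G\to0$ locally uniformly in $y>0$. For a co-rotational map, $\nu=\sin\Phi$ and $v=\p_t\Phi$. So $z/\hat\lam\to1$, $\beta/b\to-1$, and $\theta=0$ for $t$ near $T$.

In the rescaled variables,
\[
A^*w=\cl LG+O(G^2/y^2),\qquad A\hat v=A_1(\hat v-b\ph)+O(|G||\hat v|/y).
\]
Both are $O(b^2)$ in $L^2$, by \eqref{eq:RR} and the $L^4$ bound. By \eqref{eq:XY}, there is $K_0\ge1$ such that $\lam Y[v]\le K_0|\beta|^2$ for $t$ near $T$.

Apply Corollary~\ref{c:line} with $K=2K_0/\omega$ from a time close to $T$, and follow the line until its distance to the origin has decreased by the factor $K$. At that time $\theta=0$, and \eqref{eq:step} gives $\lam Y[v]\le(\omega/2+o(1))|\beta|^2$. So the solution lies in $\cl U$.
\end{proof}

\end{document}
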